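\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Non-uniqueness for the Benjamin--Ono equation]{Non-uniqueness at critical regularity for limits of smooth solutions of the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Benjamin--Ono equation is a completely integrable model for long internal waves. On the line it is globally well-posed in $H^s$ for $s>-\frac12$. We show that uniqueness fails at the critical exponent $s=-\frac12$, even among strong limits of smooth solutions. Every test function, zero included, is the initial value of a continuum of global solutions that are real-analytic for $t\neq0$ and are limits of smooth solutions in $C_tH^{-1/2}_x\cap L^2_tL^\infty_x$. Moreover, away from $t=0$, the solutions issued from one such datum approximate the evolution of any other datum. The construction uses concentrating sources whose strength is renormalized as for point interactions.
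\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that, at critical regularity, a limit of smooth solutions of the Benjamin--Ono equation is not determined by its initial value. The equation is
\begin{equation}\label{BO}
u_t=\partial_x(|D|u-u^2),\qquad D=-i\partial_x,
\end{equation}
where $t,x\in\R$ and $u$ is real. It describes long internal waves in a deep stratified fluid (\cite{Be}, \cite{On}). By a smooth solution we mean one that belongs to $C(\R;H^k)$ for all $k$. Every real datum in $H^\infty$ has a unique smooth solution, its $L^2$ norm is conserved, and on bounded time intervals the dependence on the datum is continuous in $H^2$ (\cite{ABFS}).

The integrable structure of \eqref{BO} lives in the Hardy space. Set $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$, let $\Pi$ be the projection on positive frequencies, and identify the elements of $L^2_+=\Pi L^2$ with their holomorphic extensions to $\Im z>0$. Thus $u=2\Re\,\Pi u$. The Lax operator is
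$$\mathcal L_uf=Df-\Pi(uf).$$
Define $X$ by $\widehat{Xf}=i\partial_\xi\hat f$ on $\xi>0$, and give $X-2t\mathcal L_{u_0}$ the domain
$$\{f\in L^2_+:\ e^{it\xi^2}\hat f\in H^1(0,\infty)\}.$$
G\'erard proved in \cite{Ge} that for real $u_0\in H^2$ and $\Im z>0$ the operator $X-2t\mathcal L_{u_0}-z$ is invertible, and that the solution with datum $u_0$ is given by
\begin{equation}\label{Ger}
\Pi u(t,z)=\frac{\hat f(0^+)}{2\pi i},\qquad f=(X-2t\mathcal L_{u_0}-z)^{-1}\Pi u_0.
\end{equation}

\smallskip

The scaling $u\mapsto\sigma u(\sigma^2t,\sigma x)$ preserves \eqref{BO} and singles out the Sobolev exponent $s=-\frac12$. Global well-posedness on the line was obtained in $H^1$ by Tao \cite{Ta} and in $L^2$ by Ionescu and Kenig \cite{IK}. Killip, Laurens and Vi\c san \cite{KLV} reached the whole subcritical range: for $s>-\frac12$ the map from data to smooth solutions extends continuously from $H^s$ to $C([-T,T];H^s)$. In particular, a limit of smooth solutions in that space is determined by its initial value. Uniqueness without reference to approximations was proved in the energy space in \cite{BP}, for $s>\frac14$ in \cite{MP}, and slightly below $s=\frac16$ in \cite{MoP}.

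On the torus, G\'erard, Kappeler and Topalov \cite{GKT} proved well-posedness for $s>-\frac12$ and showed that the flow has no continuous extension to $H^{-1/2}$. G\'erard and Topalov \cite{GT} extended it to a space that is only logarithmically smaller. On the line, narrow solitons rule out continuity for $s<-\frac12$, see the introduction of \cite{KLV}. These negative results concern the dependence on the datum. Our question is whether two solutions of critical regularity can have the same datum. Non-uniqueness is known for other equations, for instance below the critical exponent for the viscous Burgers equation \cite{Di}, and for generalized solutions of the periodic cubic Schr\"odinger equation \cite{Ch}. We are not aware of an earlier example for \eqref{BO} among limits of smooth solutions, or among solutions that are smooth for $t>0$.

We work in the space
$$\mathcal X_T=C([-T,T];H^{-1/2}(\R))\cap L^2(-T,T;L^\infty(\R)).$$
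The second norm is scale invariant, and is the analogue of a Prodi--Serrin norm for the Navier--Stokes equations. It makes $u^2$ locally integrable, so a limit of smooth solutions in $\mathcal X_T$ solves \eqref{BO} in the ordinary sense of distributions.

\smallskip

The simplest of our solutions is explicit. For $t>0$ it is
\begin{equation}\label{U}
U=-2\,\partial_x\arg\tau_0,\qquad
\tau_0(t,x)=\frac12\log t-\frac{i\pi}4+\int_0^\infty e^{its^2}\,\frac{e^{ixs}-1}{s}\,ds.
\end{equation}
For small $t$ and $|x|\lesssim\sqrt t$ we have $\tau_0=\frac12\log t+O(1)$. There $U$ is, to leading order, the fundamental solution of the linear equation multiplied by $4\pi/|\log t|$. So $U$ is radiated by a point source whose strength vanishes at $t=0$, and its initial value is zero.

Such sources can be placed at any finite set of points, on top of any test function. Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi\geq0$ and $\int\varphi=1$, and set
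$$\varphi_\eps(x)=\frac1\eps\varphi\Big(\frac x\eps\Big),\qquad b=-\iint\log|\eta-\eta'|\,\varphi(\eta)\varphi(\eta')\,d\eta\,d\eta'.$$

\begin{theorem}\label{th}
Let $v$ be the smooth solution of \eqref{BO} with a real datum $v_0\in C_c^\infty(\R)$. Let $N\geq1$, let $x_1,\dots,x_N\in\R$ be distinct, and let $a_1,\dots,a_N\in\R$. For small $\eps>0$ denote by $u_\eps$ the smooth solution with datum
\begin{equation}\label{data}
u_\eps(0,x)=v_0(x)+\sum_{j=1}^N\frac{2\pi}{|\log\eps|+b+a_j}\,\varphi_\eps(x-x_j).
\end{equation}
As $\eps\to0$, $u_\eps$ converges in $\mathcal X_T$ for every $T>0$. The limit $u$ solves \eqref{BO} in $\mathcal D'(\R^2)$, is real-analytic for $t\neq0$, and satisfies $u(0)=v_0$ and
\begin{equation}\label{rate}
\sqrt{|t|}\,\|u(t)-v(t)\|_{L^\infty}+\|u(t)-v(t)\|^2_{H^{-1/2}}\leq\frac{C_T}{\log(2+1/|t|)},\qquad 0<|t|\leq T.
\end{equation}

For every $t\neq0$ the function $u(t)-v(t)$ is not zero, and it determines $N$ and $a_1+\dots+a_N$. Hence $v_0$ is the initial value of a continuum of such solutions.
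\end{theorem}

The data \eqref{data} are unbounded in $H^s$ for every $s>-\frac12$. By \cite{KLV}, the theorem would be false with any such $s$ in place of $-\frac12$.

The proof occupies \S\ref{sectth}. We turn \eqref{Ger} into an integral equation on the support of the datum. Its kernel is the integral of a Hilbert kernel against a quadratic phase. As in the work of Banica and Vega on the binormal flow \cite{BV}, the range where the phase does not oscillate yields a logarithm, and the rest is bounded. Here the logarithm cancels the term $|\log\eps|$ in \eqref{data}, and an $N\times N$ system survives in the limit. We then have to show that its determinant has no zeros up to the real axis, and to find bounds that are uniform down to $t=0$.

This renormalization of the coupling is the classical one for point interactions of the Laplacian in the plane \cite[Chapter I.5]{AGHH}. For \eqref{BO}, concentrating data with an inverse logarithmic amplitude were used on the torus in \cite{GT}, following \cite{GKT}, to disprove weak continuity of the flow. A related effect at large times, namely decay faster than the self-similar rate with a universal profile, was found by Gassot, G\'erard and Miller \cite{GGM}.

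In \S\ref{sectN} we let the number of points tend to infinity. We obtain that the solutions with datum $v_0$ approximate, for $t\neq0$, every solution constructed in \cite{KLV} (Theorem \ref{thN}).

\smallskip

Throughout, $\gamma$ is Euler's constant, $\log_+=\max(\log,0)$, and $\log(y+i0)=\log|y|+i\pi\mathbf 1_{y<0}$. Constants $C_T$ may depend on $T$ and on the fixed data, but not on $t$, $z$ or $\eps$.

\section{Proof of Theorem \ref{th}}\label{sectth}

The map $u(t,x)\mapsto u(-t,-x)$ preserves \eqref{BO} and the form of \eqref{data}, so we only consider positive times. We set
$$\Omega=\{(t,z):t>0,\ \Im z\geq0\},\qquad \mathcal O=\{(t,z)\in\C^2:t\neq0,\ |\arg t|<\tfrac\pi{16}\}.$$
We fix a compact interval $I$ whose interior contains the support of $v_0$ and the points $x_j$. We use the bilinear pairing $\langle f,g\rangle=\int_Ifg$.

\subsection{The logarithmic part of an oscillatory kernel}

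Let $\mathcal C_\theta$ be the ray $e^{i\theta}[0,\infty)$. For $(t,z)\in\mathcal O$ and real $y\neq y'$ define
\begin{equation}\label{defk}
E(t,z)=\int_{\mathcal C_{\pi/8}}e^{its^2+izs}\,ds,\qquad
k(y,y')=\int_{\mathcal C_{\pi/8}}\frac{e^{its^2+i(z-y')s}}{s+\frac{y-y'}{2t}}\,ds,
\end{equation}
and
\begin{equation}\label{deflambda}
\lambda(t,z)=\log(2\sqrt t)-\frac\gamma2+\frac{i\pi}4+i\int_0^zE(t,\zeta)\,d\zeta.
\end{equation}
The dependence of $k$ on $(t,z)$ is left implicit. On $\Omega$ we also set
$$\rho(y)=\frac{\sqrt t+|z-y|}t,\qquad
M(t,z)=\frac1{\sqrt t+|z|}+\frac{\mathbf 1_{\Re z<0}}{\sqrt t}\,e^{\frac{\Re z\,\Im z}{2t}}.$$

\begin{lemma}\label{kernel}
\emph{(i)} The function $k(y,y')+\log(y-y'+i0)$ extends continuously to $\mathcal O\times\R^2$ and is holomorphic in $(t,z)$. Its value at $y=y'$ is $\lambda(t,z-y)$. For $t>0$ and $\Im z>0$,
\begin{equation}\label{lambdainf}
|\lambda(t,z)-\log(2t)+\gamma+\log(-iz)|\leq t/(\Im z)^2.
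\end{equation}

\emph{(ii)} There is a universal constant $C$ such that, on $\Omega$,
\begin{equation}\label{klog}
\Big|k(y,y')-\log_+\frac1{|y-y'|\rho(y')}\Big|\leq C,\qquad |E(t,z)|\leq CM(t,z).
\end{equation}
\end{lemma}

\begin{proof}
(i) Put $d=\frac{y-y'}{2t}$. On $\mathcal C_{\pi/8}$ we have $|s+d|\geq c(|s|+|d|)$. Subtract $\mathbf 1_{|s|\leq1}$ from the numerator in the definition of $k$. By dominated convergence the resulting integral is continuous up to $d=0$, and it is holomorphic in $(t,z)$. The subtracted part equals
$$\log(e^{i\pi/8}+d)-\log(y-y'+i0)+\log(2t),$$
with arguments taken in $(-\frac{7\pi}8,\frac{9\pi}8)$. This gives the extension.

For $(t,z)\in\Omega$ we can rotate the ray back to the real axis, and the value at $y=y'$ becomes
$$\log(2t)+\lim_{\delta\to0}\Big(\int_\delta^\infty e^{its^2+i(z-y)s}\,\frac{ds}s+\log\delta\Big).$$
Its $z$-derivative is $iE(t,z-y)$. Recall that
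$$\int_\delta^\infty e^{i\zeta s}\,\frac{ds}s=-\gamma-\log(-i\zeta\delta)+o(1),\qquad \Im\zeta\geq0,\ \zeta\neq0.$$
After the change of variable $s\mapsto ts^2$, this shows that the value at $z=y$ is $\lambda(t,0)$. So the diagonal value is $\lambda(t,z-y)$ on $\Omega$, and by analyticity on $\mathcal O$. The same formula and $|e^{its^2}-1|\leq ts^2$ give \eqref{lambdainf}.

(ii) Now put $\zeta=\frac{z-y'}{\sqrt t}$ and $d=\frac{y-y'}{2\sqrt t}$, so that $|d|(1+|\zeta|)=\frac12|y-y'|\rho(y')$. By scaling $k=\Phi_{\pi/8}$, where
$$\Phi_\theta=\int_{\mathcal C_\theta}\frac{e^{i\sigma^2+i\zeta\sigma}}{\sigma+d}\,d\sigma.$$
Choose $\theta=\frac\pi8$ if $|\zeta|\leq1$ or $0\leq\arg\zeta\leq\frac{3\pi}4$, and $\theta=-\frac{5\pi}8$ otherwise. On $\mathcal C_\theta$ we then have
$$|e^{i\sigma^2+i\zeta\sigma}|\leq Ce^{-c|\sigma|(1+|\zeta|)},\qquad|\sigma+d|\geq c(|\sigma|+|d|).$$
The part $|\sigma|\geq(1+|\zeta|)^{-1}$ of $\Phi_\theta$ is therefore bounded. On the remaining part the exponential is $1+O(|\sigma|(1+|\zeta|))$. Hence
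$$\Phi_\theta=\log\Big|1+\frac{e^{i\theta}}{d(1+|\zeta|)}\Big|+O(1)=\log_+\frac1{|d|(1+|\zeta|)}+O(1).$$

It remains to bound $\Phi_{\pi/8}-\Phi_{-5\pi/8}$ when $\frac{3\pi}4<\arg\zeta\leq\pi$. We deform the union of the two rays into the line $-\frac\zeta2+e^{i\pi/4}\R$. This line crosses the real axis at a positive point, so the negative half-axis stays on the same side of both contours. Thus the pole $\sigma=-d$ can contribute only if $d<0$, and then its residue has modulus $e^{-|d|\Im\zeta}\leq1$. The integral over the line has the form
$$e^{-i\zeta^2/4}\int_\R\frac{e^{-r^2}}{r-\omega}\,dr,\qquad |e^{-i\zeta^2/4}|=e^{\Re\zeta\,\Im\zeta/2}\leq1,$$
and the Cauchy integral of a Gaussian is bounded uniformly in $\omega\notin\R$. The one value of $d$ for which the pole lies on the line is covered by continuity.

The same contours, without the denominator, give $|E(1,\zeta)|\leq CM(1,\zeta)$. The bound on $E(t,z)$ follows by scaling.
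\end{proof}

Let $K$ be the operator on $L^2(I)$ with kernel $k$. By (i) it is Hilbert--Schmidt and holomorphic on $\mathcal O$. Also $k(y,\cdot)$ and $k(\cdot,y)$ are continuous functions of $(t,z,y)$ with values in $L^2(I)$. Since $\rho\geq t^{-1/2}$, (ii) gives
\begin{equation}\label{kT}
|k(y,y')|\leq C_T\big(1+\big|\log|y-y'|\big|\big),\qquad (t,z)\in\Omega,\ t\leq T.
\end{equation}
For fixed $t>0$ and $z=i\beta$, $\beta\to+\infty$, dominated convergence gives first $k(y,y')\to0$ for $y\ne y'$, and then
\begin{equation}\label{kzero}
\|k(y,\cdot)\|_{L^2(I)}\to0,\qquad\|K\|_{HS}\to0.
\end{equation}
Finally, differentiating \eqref{defk} we find $\partial_zk=iE(t,z-y')-\frac i{2t}(y-y')k$. We write $E$ also for the function $y\mapsto E(t,z-y)$, and $Y$ for multiplication by $y$. The last identity then reads
\begin{equation}\label{dK}
\mathcal DK=i\langle E,\cdot\rangle1,\qquad\mathcal D:=\partial_z+\frac i{2t}[Y,\,\cdot\,].
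\end{equation}

\subsection{An integral equation for smooth solutions}

\begin{lemma}\label{smooth}
Let $u$ be a smooth solution whose datum $u_0=2\pi V$ is supported in $I$, and let $w=\Pi u$. For $(t,z)\in\Omega$ the operator $1-KV$ is invertible on $L^2(I)$, and for $t\leq T$ its inverse is bounded by a constant depending only on $T$, $I$ and $u_0$. With $\psi=(1-KV)^{-1}1$ we have
\begin{equation}\label{rep}
w(t,z)=\langle E,V\psi\rangle,\qquad t\,|w(t,z)|^2\leq-\Im\langle1,V\psi\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Im z>0$, take $f$ from \eqref{Ger}, and set $\psi=1-2tf$ and $g=u_0\psi$. Then $(X-2tD-z)f=\Pi g$. This is an ordinary differential equation for $\hat f$, whose only square integrable solution is
$$\hat f(\xi)=i\int_0^\infty e^{it(s^2+2s\xi)+izs}\,\hat g(\xi+s)\,ds,\qquad\xi>0.$$
At $\xi=0^+$ we get $w=\langle E,V\psi\rangle$. For $\beta>0$, Fourier inversion and Fubini's theorem give
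$$-2tf(y+i\beta)=\frac1{2\pi}\int_Ig(y')\int_0^\infty\frac{e^{its^2+i(z-y')s}}{s+\frac{y+i\beta-y'}{2t}}\,ds\,dy'.$$
The pole lies in the lower half-plane, so we can rotate the contour to $\mathcal C_{\pi/8}$ and then let $\beta\to0$. We obtain $\psi=1+KV\psi$ on $I$.

On the Fourier side $X-2tD=e^{-it\xi^2}\,i\partial_\xi\,e^{it\xi^2}$, so $\Im\int\bar f\,(X-2tD)f=-|\hat f(0^+)|^2/4\pi$. We multiply the equation for $f$ by $\bar f$, integrate, and take imaginary parts:
$$\pi|w(t,z)|^2+\Im z\,\|f\|_{L^2}^2=\Im\int u_0f=-\frac\pi t\,\Im\langle1,V\psi\rangle.$$
This proves \eqref{rep} at the points of $\Im z>0$ where $1-KV$ is invertible.

To prove invertibility we use the regularized determinant (\cite[Chapter 9]{Si}, \cite[\S XI.6]{DS}). For a Hilbert--Schmidt operator $B$, $\det_2(1-B)$ is analytic in $B$ and vanishes exactly when $1-B$ is not invertible. Elsewhere
\begin{gather*}
\partial\log{\det}_2(1-B)=-\operatorname{tr}\big(((1-B)^{-1}-1)\,\partial B\big),\\
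\|(1-B)^{-1}\|\leq|{\det}_2(1-B)|^{-1}e^{C(1+\|B\|_{HS}^2)}.
\end{gather*}
Take $B=KV$ and $\Delta=\det_2(1-B)$. For fixed $t$, $\Delta$ is entire in $z$, and $\Delta(t,i\beta)\to1$ by \eqref{kzero}. By \eqref{dK},
$$\partial_zB=i\langle E,V\,\cdot\,\rangle1-\frac i{2t}[Y,B].$$
The commutator does not contribute to the trace, because $(1-B)^{-1}-1$ is Hilbert--Schmidt and commutes with $B$. So where $\Im z>0$ and $\Delta\neq0$,
$$\partial_z\log\Delta=-i\big(w-\langle E,V\rangle\big).$$
Now $\langle E,V\rangle$ is the linear evolution of $\Pi u_0$. Duhamel's formula gives $w-\langle E,V\rangle=-\partial_z\Theta$, where
$$\Theta(t,z)=\frac1{2\pi}\int_0^t\int_0^\infty e^{i(t-t')\xi^2+iz\xi}\,\widehat{u^2}(t',\xi)\,d\xi\,dt'.$$
Since $u^2\in C(\R;H^1)$, the function $\Theta$ is continuous and bounded on $\Omega\cap\{t\leq T\}$, and it tends to zero as $\Im z\to\infty$. Therefore $\Delta=e^{i\Theta}$ on $\Omega$, and $|\Delta|$ is bounded from below for $t\leq T$. Together with \eqref{kT} this bounds $(1-KV)^{-1}$. Finally, \eqref{rep} extends to $\Im z=0$ by continuity.
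\end{proof}

We use the lemma to absorb the background $v_0$ into the kernel. From now on $V=v_0/2\pi$. The operator $R=V(1-KV)^{-1}$ is holomorphic in a neighborhood of $\Omega$ in $\mathcal O$, and $(1-KV)^{-1}=1+KR$. Set
\begin{gather*}
r(y,y')=\langle k(y,\cdot),R\,k(\cdot,y')\rangle,\qquad p(y)=1+\langle k(y,\cdot),R1\rangle,\\
e(y')=E(t,z-y')+\langle E,R\,k(\cdot,y')\rangle.
\end{gather*}
These functions are continuous in all their variables and holomorphic in $(t,z)$ near $\Omega$. On $\Omega\cap\{t\leq T\}$, by \eqref{klog}, \eqref{kT} and Lemma \ref{smooth},
\begin{equation}\label{rpe}
|r|+|p|\leq C_T,\qquad|e(y')|^2\leq C_T\Big(M(t,z-y')^2+\int_IM(t,z-y)^2\,dy\Big).
\end{equation}
The operator $K_v=(1-KV)^{-1}K$ has kernel $k_v=k+r$. Since $\mathcal D$ is a derivation and $\mathcal DV=0$, \eqref{dK} yields
\begin{equation}\label{dKv}
\mathcal DK_v=(1+KR)(\mathcal DK)(1+RK)=i\langle e,\cdot\rangle p.
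\end{equation}

Let $h$ be real, smooth and supported in $I$, and apply Lemma \ref{smooth} to the datum $v_0+2\pi h$. We have
$$1-K(V+h)=(1-KV)(1-K_vh),$$
so $1-K_vh$ is invertible on $\Omega$. The corresponding $\psi$ satisfies $V\psi=R(1+K(h\psi))$. It follows that
\begin{equation}\label{dressed}
\psi=p+K_v(h\psi),\qquad w-\Pi v=\langle e,h\psi\rangle,
\end{equation}
and that, with a constant independent of $h$,
\begin{equation}\label{charge}
|\langle1,(V+h)\psi\rangle|\leq C_T(1+\|h\psi\|_{L^1}).
\end{equation}

\subsection{The limit for positive times}

Let $L=|\log\eps|$ and $W_\eps=\Pi(u_\eps-v)$. The datum \eqref{data} corresponds to
$$h=\sum_j\frac{\varphi_\eps(\cdot-x_j)}{L+b+a_j}.$$
We work in $\mathcal H=L^2(\varphi\,d\eta;\C^N)$ and denote by $P$ the orthogonal projection on the constants, which we identify with $\C^N$. In terms of $q_j(\eta)=\psi(x_j+\eps\eta)/(L+b+a_j)$, equations \eqref{dressed} become
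\begin{equation}\label{system}
\mathcal A_\eps q=\big(p(x_j+\eps\eta)\big)_j,\qquad W_\eps=\sum_j\int e(x_j+\eps\eta)\,q_j(\eta)\,\varphi(\eta)\,d\eta,
\end{equation}
where
$$(\mathcal A_\eps q)_j(\eta)=(L+b+a_j)q_j(\eta)-\sum_l\int k_v(x_j+\eps\eta,x_l+\eps\eta')\,q_l(\eta')\,\varphi(\eta')\,d\eta'.$$
The limit will be expressed through the vectors $\mathbf p=(p(x_j))_j$, $\mathbf e=(e(x_j))_j$ and the matrix
\begin{equation}\label{Gamma}
\Gamma_{jj}=a_j+\frac{i\pi}2-\lambda(t,z-x_j)-r(x_j,x_j),\qquad\Gamma_{jl}=-k_v(x_j,x_l)\quad(j\neq l).
\end{equation}
Let $\tau=\det\Gamma$. For fixed $t$ and $\beta\to+\infty$, \eqref{lambdainf} and \eqref{kzero} give $\Gamma(t,i\beta)=\operatorname{diag}(a_j+\mu)+o(1)$, with $\mu=\log\frac\beta{2t}+\gamma+\frac{i\pi}2$. Hence
\begin{equation}\label{tauinf}
\tau(t,i\beta)=\mu^N+\Big(\sum_ja_j+o(1)\Big)\mu^{N-1}.
\end{equation}

\begin{lemma}\label{limit}
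The function $\tau$ does not vanish on $\Omega$. Uniformly on compact subsets of $\Omega$, as $\eps\to0$, we have $\mathcal A_\eps^{-1}\to\Gamma^{-1}P$ in operator norm and
\begin{equation}\label{W}
W_\eps\to W:=\mathbf e^{\top}\Gamma^{-1}\mathbf p=i\,\frac{\partial_z\tau}\tau.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{kernel}(i), locally uniformly in $(t,z)$ and uniformly in $\eta,\eta'\in[-1,1]$,
$$k_v(x_j+\eps\eta,x_j+\eps\eta')=L-\log(\eta-\eta'+i0)+\lambda(t,z-x_j)+r(x_j,x_j)+o(1).$$
For $j\neq l$ the kernel tends to $k_v(x_j,x_l)$. The average of $\log(\eta-\eta'+i0)$ with respect to $\varphi(\eta)\varphi(\eta')$ is $-b+\frac{i\pi}2$. Therefore
$$\mathcal A_\eps=L(1-P)+\mathcal B_\eps,\qquad\|\mathcal B_\eps\|=O(1),\qquad P\mathcal B_\eps P\to\Gamma.$$
The compression of $\mathcal A_\eps$ to the range of $1-P$ has an inverse of norm $O(1/L)$, so its Schur complement tends to $\Gamma$. This proves $\mathcal A_\eps^{-1}\to\Gamma^{-1}P$ and $W_\eps\to W$ on compact subsets of $\Omega\cap\{\tau\neq0\}$.

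Subtracting \eqref{dK} from \eqref{dKv} we get an identity between continuous kernels. On the diagonal it reads $\partial_zr(y,y)=ip(y)e(y)-iE(t,z-y)$. We combine it with $\partial_z\lambda=iE$, and use \eqref{dKv} itself off the diagonal, to obtain
$$\partial_z\Gamma_{jl}=-ip(x_j)e(x_l)-\frac i{2t}(x_j-x_l)\Gamma_{jl}.$$
The last term is a commutator with $\Gamma$, so it does not contribute to $\operatorname{tr}(\Gamma^{-1}\partial_z\Gamma)$. This gives the last equality in \eqref{W} where $\tau\neq0$.

It remains to exclude zeros. Fix $t>0$. By \eqref{tauinf} there is $z_0$ with $\Im z_0>0$ and $\tau(t,z_0)\neq0$. In particular the zeros of $\tau(t,\cdot)$ in the closed upper half-plane are isolated and of finite order. By \eqref{rep}, the function $t|\Pi u_\eps(t,\cdot)|^2$ is bounded by the nonnegative harmonic function
$$H_\eps=-\Im\langle1,(V+h)\psi\rangle.$$
At $z_0$ the quantity $\|h\psi\|_{L^1}\leq\sqrt N\|q\|_{\mathcal H}$ stays bounded as $\eps\to0$, so by \eqref{charge} the same is true of $H_\eps(z_0)$. Harnack's inequality gives $H_\eps(z)\leq C(1+|z|^2)/\Im z$, with $C$ independent of $\eps$. In the limit,
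$$t\,|\Pi v(t,z)+W(t,z)|^2\leq C\,\frac{1+|z|^2}{\Im z}\qquad\text{if }\Im z>0,\ \tau(t,z)\neq0.$$
Suppose that $\tau(t,\cdot)$ had a zero of order $m\geq1$ at some $z_1$ with $\Im z_1\geq0$. Then $|W(t,z_1+i\beta)|^2\sim m^2/\beta^2$ as $\beta\to0^+$. Since $\Pi v$ is bounded, this contradicts the last inequality.
\end{proof}

Both $\Pi v=\langle E,R1\rangle$ and $W$ are holomorphic near $\Omega$. So the function
\begin{equation}\label{defu}
u=v+2\Re W=v-2\,\partial_x\arg\tau
\end{equation}
is real-analytic on $(0,\infty)\times\R$, and $u_\eps\to u$ locally uniformly there. For $v_0=0$, $N=1$, $x_1=0$ and $a_1=\log2-\frac\gamma2$ we have $\tau=-\tau_0$, and we recover \eqref{U}.

\subsection{Bounds near the initial time and convergence in the critical norms}

We now control $W_\eps$ for small $t$ and for large $z$. Set
$$\Lambda(t,z)=\log\Big(2+\frac1t+|z|\Big),\qquad d\nu_\eps=\Big(\mathbf 1_I(y)+\sum_j\varphi_\eps(y-x_j)\Big)dy.$$
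For small $\eps$ the measure $\nu_\eps$ is supported in $I$, and its mass is $|I|+N$.

\begin{lemma}\label{uniform}
Let $T>0$. For all $\eps$ small enough and all $(t,z)\in\Omega$ with $t\leq T$,
\begin{equation}\label{major}
|W_\eps(t,z)|^2\leq C_T\Big(\frac1{L^2}+\frac1{\Lambda(t,z)^2}\Big)\int M(t,z-y)^2\,d\nu_\eps(y).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rpe}, \eqref{system} and the Cauchy--Schwarz inequality it is enough to show that
\begin{equation}\label{inverse}
\|\mathcal A_\eps^{-1}\|\leq C_T(L^{-1}+\Lambda^{-1}).
\end{equation}
Put $\ell_j=\log_+\frac1{\eps\rho(x_j)}$. For $|y'-x_j|\leq\eps$ we have
$$\Big|\log_+\frac1{\eps\rho(y')}-\ell_j\Big|\leq\log2.$$
Indeed, if $t\geq\eps^2$ then $\frac12\leq\rho(y')/\rho(x_j)\leq2$, and if $t\leq\eps^2$ both logarithms vanish. By \eqref{klog} it follows that
$$k(x_j+\eps\eta,x_j+\eps\eta')=\ell_j+O\big(1+\big|\log|\eta-\eta'|\big|\big).$$
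The kernel $r$ and the blocks with $j\neq l$ are bounded, by \eqref{rpe} and \eqref{kT}. Therefore
$$\|\mathcal A_\eps-(L-\operatorname{diag}(\ell_j)P)\|\leq C_T.$$
The operator $L-\operatorname{diag}(\ell_j)P$ is self-adjoint, and it is bounded from below by
$$\min_j(L-\ell_j)=\min\big(L,\min_j\log\rho(x_j)\big)\geq\min\big(L,\tfrac12\Lambda-C_T\big).$$
Here we used that $\rho(x_j)\geq c_T(t^{-1/2}+|z|)$ for $t\leq T$. A Neumann series gives \eqref{inverse} as soon as $L$ and $\Lambda$ exceed some constant $\Lambda_0$. The remaining set $\{t\leq T,\ \Lambda\leq\Lambda_0\}$ is compact in $\Omega$, and there \eqref{inverse} follows from Lemma \ref{limit}.
\end{proof}

We start with the convergence in $C([0,T];H^{-1/2})$. Let $S$ be the strip $\{z=x+i\beta:0<\beta<1\}$. By Plancherel's theorem, for real $f$,
$$\|f\|^2_{H^{-1/2}}\simeq\iint_S|\Pi f|^2\,dx\,d\beta.$$
For small $\delta>0$ put $S_\delta(t)=S$ if $t<\delta$, and $S_\delta(t)=S\cap\{|x|>1/\delta\}$ if $t\geq\delta$. We claim that
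\begin{equation}\label{tail}
\iint_{S_\delta(t)}|W_\eps(t,z)|^2\,dx\,d\beta\leq\frac{C_T}L+\frac{C_T}{|\log\delta|},\qquad0<t\leq T.
\end{equation}
By conservation of the $L^2$ norm, the layer $\beta<\eps$ contributes at most
$$\eps\|u_\eps(t)-v(t)\|^2_{L^2}\leq C(\eps+L^{-2}).$$
For $\beta\geq\eps$ we use \eqref{major}. The definition of $M$ gives
$$\int_\R M(t,x+i\beta)^2\,dx\leq\frac C\beta,\qquad\int_0^1M(t,x+i\beta)^2\,d\beta\leq\frac{C_T}{t+|x|}.$$
By the first bound, the term with $L^{-2}$ contributes at most $C_TL^{-2}\int_\eps^1d\beta/\beta=C_T/L$. By the second, the term with $\Lambda^{-2}$ contributes at most
$$C_T\sup_{y\in I}\int\frac{dx}{(t+|x-y|)\log^2(2+\frac1t+|x|)},$$
where the integral is over $|x|>1/\delta$ if $t\geq\delta$, and over $\R$ if $t<\delta$. In the first case it is $O(1/|\log\delta|)$. In the second case each of the regions $|x|\leq1/t$ and $|x|>1/t$ gives $O(1/|\log t|)$. This proves \eqref{tail}.

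The pairs $(t,z)\in(0,T]\times S$ not covered by \eqref{tail} lie in a compact subset of $\Omega$, where $W_\eps$ converges uniformly. Each $u_\eps$ is continuous at $t=0$, so $(u_\eps)$ is Cauchy in $C([0,T];H^{-1/2})$. For $t>0$ its limit is \eqref{defu}, and $\Pi(u-v)=W$. Taking $\delta=2t$ in \eqref{tail} and letting $\eps\to0$ we get the $H^{-1/2}$ bound in \eqref{rate} for small $t$. For the other values of $t$ it holds by continuity. In particular $u(0)=v_0$.

We turn to $L^2(0,T;L^\infty)$. Since $M\leq2/\sqrt t$, Lemma \ref{uniform} gives
\begin{equation}\label{sup}
|W_\eps|\leq\frac{C_T}{\sqrt t}\Big(\frac1L+\frac1\Lambda\Big),\qquad|W|\leq\frac{C_T}{\sqrt t\,\Lambda}.
\end{equation}
This completes the proof of \eqref{rate}. Let $d_\eps(t)=\|u_\eps(t)-u(t)\|_{L^\infty}$. For fixed $t>0$ we have $d_\eps(t)\to0$, by Lemma \ref{limit} for bounded $x$ and by \eqref{sup} for large $x$. Moreover
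$$d_\eps(t)\leq\frac{C_T}{L\sqrt t}+\min\big(d_\eps(t),G(t)\big),\qquad G(t)=\frac{C_T}{\sqrt t\,\log(2+1/t)}\in L^2(0,T).$$
The first term has norm $O(L^{-1/2})$ in $L^2(\eps^2,T)$. The second tends to zero in $L^2(0,T)$ by dominated convergence.

On $(0,\eps^2)$ we use the scaling. The solution $\eps u_\eps(\eps^2t,\eps x)$ has datum
$$\eps v_0(\eps x)+\sum_j\frac{2\pi}{L+b+a_j}\,\varphi\Big(x-\frac{x_j}\eps\Big),$$
which tends to zero in $H^2$. By continuity of the flow, $\sup_{0\leq t\leq\eps^2}\eps\|u_\eps(t)\|_{L^\infty}\to0$. So the norm of $u_\eps$ in $L^2(0,\eps^2;L^\infty)$ tends to zero, and the same holds for $u$ by \eqref{rate}. We have proved that $u_\eps\to u$ in $\mathcal X_T$. Then $u_\eps^2\to u^2$ in $L^1(-T,T;L^\infty)$, and $u$ solves \eqref{BO} in $\mathcal D'(\R^2)$.

Finally, fix $t>0$. The function $u(t)-v(t)$ determines $W(t,\cdot)$, and hence, by \eqref{W}, it determines $\tau(t,\cdot)$ up to a constant factor. The expansion \eqref{tauinf} shows that $\tau(t,\cdot)$ is not constant, so $u(t)\neq v(t)$. It also determines successively $N$, the constant factor, and $\sum_ja_j$. Theorem \ref{th} is proved.

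\section{Many points}\label{sectN}

When $|a_j|$ is large, \eqref{Gamma} indicates that at times of order one the point $x_j$ acts like a mass $2\pi/a_j$, although it does not appear in the initial value. Many weak points should then act like a change of datum. This is analogous to the approximation of potentials by point interactions for Schr\"odinger operators \cite{BFT}.

Let $\tilde v$ be the smooth solution with a real datum $\tilde v_0\in C_c^\infty(\R)$, $\tilde v_0\neq v_0$. Choose $I$ containing both supports in its interior, and set $h=(\tilde v_0-v_0)/2\pi$. By \eqref{dressed},
\begin{equation}\label{target}
\Pi(\tilde v-v)=\langle e,h(1-K_vh)^{-1}p\rangle\qquad\text{on }\Omega.
\end{equation}
Let $\mathcal O'\subset\mathcal O$ be the open set where both $1-KV$ and $1-K(V+h)$ are invertible. It contains $\Omega$, and the right-hand side of \eqref{target} is holomorphic on it.

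Divide $I$ into $n$ equal intervals $I_j$ with midpoints $y_j$, and put $m_j=|I_j|\,h(y_j)$. For large $n$ some $m_j$ is not zero. Let $u^{(n)}=v+2\Re W^{(n)}$ be the solution given by Theorem \ref{th} for the points $y_j$ with $m_j\neq0$ and the parameters
$$a_j=1/m_j.$$
Denote by $h_n,p_n,e_n$ the step functions equal on $I_j$ to $h(y_j),p(y_j),e(y_j)$. Let $K_n$ be the operator whose kernel on $I_j\times I_l$ is
$$k_v(y_j,y_l)\quad\text{if }j\neq l,\qquad\lambda(t,z-y_j)+r(y_j,y_j)-\frac{i\pi}2\quad\text{if }j=l.$$
If $1-K_nh_n$ is invertible, then $(1-K_nh_n)^{-1}p_n$ is a step function. Call its values $\psi_j$. By \eqref{Gamma}, the vector $q=(m_j\psi_j)_{m_j\neq0}$ solves $\Gamma q=\mathbf p$. So at such points of $\Omega$, \eqref{W} gives
\begin{equation}\label{Wn}
W^{(n)}=\langle e_n,h_n(1-K_nh_n)^{-1}p_n\rangle.
\end{equation}

Now let $(t,z)$ range over a compact subset of $\mathcal O'$. The functions $h_n,p_n,e_n$ converge uniformly to $h,p,e$. We claim that $K_n\to K_v$ uniformly in Hilbert--Schmidt norm. The kernel $k_v(y,y')+\log(y-y'+i0)$ is uniformly continuous. The kernel of $K_n$ is bounded on the diagonal squares, whose total area tends to zero. On $I_j\times I_l$ with $j\neq l$ we have $\frac12|y-y'|\leq|y_j-y_l|\leq|I|$, and therefore
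$$|\log(y_j-y_l+i0)|\leq C+\big|\log|y-y'|\big|.$$
The claim follows by dominated convergence.

Consequently $1-K_nh_n$ is invertible on the compact set for large $n$, and the right-hand side of \eqref{Wn} converges uniformly there to that of \eqref{target}. These functions are holomorphic in $(t,z)$, so all their derivatives converge too. The same solutions $u^{(n)}$ serve for negative times, by the symmetry $u(t,x)\mapsto u(-t,-x)$. If $\tilde v_0=v_0$ we simply take $u^{(n)}=v$.

Two diagonal arguments extend the conclusion. First, let $\tilde v$ be the solution of \cite{KLV} with a datum in $H^s$, $s>-\frac12$. It is the limit in $C([-T,T];H^s)$, for every $T$, of smooth solutions $\tilde v_m$ with data in $C_c^\infty$. For each $m$ we choose a solution with datum $v_0$ that is within $1/m$ of $\tilde v_m$ on $\{\frac1m\leq|t|\leq m,\ |x|\leq m\}$. Second, each of these solutions is a limit in $\mathcal X_T$ of smooth solutions with data in $C_c^\infty$, and $v_0$ can be taken as close as we wish to any real element of $H^{-1/2}$. We have proved the following statement.

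\begin{theorem}\label{thN}
Let $v_0\in C_c^\infty(\R)$ be real, and let $\tilde v$ be the solution of \eqref{BO} given by \cite{KLV} for a real datum $\tilde v_0\in H^s(\R)$, $s>-\frac12$. There is a sequence of solutions $u^{(n)}$ of \eqref{BO}, each real-analytic for $t\neq0$ and each a limit of smooth solutions in $\mathcal X_T$ for all $T$, such that
$$u^{(n)}(0)=v_0\ \text{ for all }n,\qquad u^{(n)}\to\tilde v\ \text{ in }\mathcal D'(\{t\neq0\}).$$
If $\tilde v_0\in C_c^\infty(\R)$, the convergence is locally uniform on $\{t\neq0\}$, together with all derivatives.

Moreover, every real $f\in H^{-1/2}(\R)$ is the limit in $H^{-1/2}$ of test functions whose smooth solutions converge to $\tilde v$ in $\mathcal D'(\{t\neq0\})$. In particular no extension of the flow map is continuous at any point of $H^{-1/2}(\R)$, even with values in distributions.
\end{theorem}

\end{document}
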